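\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\io}{\int_\Omega}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}

\begin{center}
{\Large\bf Global entropy solutions for large data in\\
one-dimensional nonlinear thermoelasticity\\
with heat conduction}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\footnotesize
{\bf Abstract.}
We study an inviscid, heat-conducting bar whose stress is the sum of a nonlinear function of the strain and a linear function of the temperature. Classical solutions of this system can break down in finite time. For elastic laws with one inflection point and a mild growth condition, we prove that a global entropy solution exists for data of arbitrary size. It conserves the total energy locally, so that the energy lost in shocks reappears as heat, and it satisfies the Clausius--Duhem inequality. Strain and velocity are bounded and the temperature is bounded away from zero, uniformly in time. The solution converges exponentially to equilibrium and coincides with the classical solution as long as the latter exists. The main step is a maximum principle for Riemann invariants corrected by a localized primitive of the temperature.
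\end{quote}

\section{Introduction and results}

The subject of this paper is the system of one-dimensional thermoelasticity
\begin{align}
&u_t-v_x=0, \label{e1}\\
&v_t-(\sigma(u)-\mu\theta)_x=0, \label{e2}\\
&\bigl(\theta+W(u)+\tfrac12v^2\bigr)_t-\bigl((\sigma(u)-\mu\theta)v\bigr)_x=\kappa\theta_{xx} \label{e3}
\end{align}
in $\Omega\times(0,\infty)$, where $\Omega=\R/\mathbb Z$. We impose the Clausius--Duhem inequality
\begin{equation}\label{e4}
(\ln\theta+\mu u)_t-\kappa(\ln\theta)_{xx}\ge\kappa|(\ln\theta)_x|^2
\end{equation}
and the initial condition
\begin{equation}\label{e5}
(u,v,\theta)(0)=(u_0,v_0,\theta_0)\quad\mbox{in }\Omega .
\end{equation}
The unknowns are the {\it strain} $u$, the {\it velocity} $v$ and the {\it absolute temperature} $\theta$. A bar with clamped and insulated ends is included by reflection (Remark~\ref{clamped}).

The system comes from the free energy $W(u)+\theta-\theta\ln\theta-\mu\theta u$ and the Fourier law. Thus $\sigma=W'$ is the elastic stress, $\mu$ is the thermal stress coefficient, $\kappa>0$ is the conductivity, and $\ln\theta+\mu u$ is the entropy. Density, specific heat and length have been scaled to $1$. Examples of admissible elastic laws are
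\begin{align}
&\sigma(r)=r+r^3 \quad\mbox{or}\quad \sigma(r)=\sinh r, && r\in\R, \label{ex1}\\
&\sigma(r)=(1+r)^2-(1+r)^{-\gamma}\quad(\gamma>1), && r>-1. \label{ex2}
\end{align}
In \eqref{ex2} the singularity opposes the interpenetration of matter.

For smooth solutions, \eqref{e3} reduces to
\begin{equation}\label{heat}
\theta_t-\kappa\theta_{xx}=-\mu\theta v_x ,
\end{equation}
and \eqref{e4} is an equality. Slemrod \cite{Sl} showed that small smooth data produce global classical solutions (see also \cite{RS,JR}). This fails for large data. Dafermos and Hsiao \cite{DH86} and Hrusa and Messaoudi \cite{HM} proved, for special laws in which the elastic and thermal stresses are additive, that heat conduction does not prevent singularities. It is then natural to ask whether the motion can be continued as a weak solution obeying both laws of thermodynamics. Such a solution cannot satisfy \eqref{heat}, because each shock adds a singular heat source to the right-hand side.

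The large-data results known to us remove one of the features of this problem.
\begin{itemize}
\item With viscosity there are no shocks, and smooth solutions are global \cite{DH82}.
\item For {\it linear} $\sigma$ there are no shocks either. Global regularity and convergence to equilibrium are due to Bies and Cie\'slak \cite{BC1,BC2}. Rates, rough data and more general thermal laws are studied in \cite{CJS,Wi1,Wi2,Pre}. For several dimensions see \cite{CMT,BCF}.
\item In the isothermal case, DiPerna \cite{DP} constructed bounded entropy solutions by compensated compactness.
\item Chen and Dafermos \cite{CD} extended that method to a special class of thermoelastic media which do not conduct heat.
\end{itemize}
Compensated compactness has also been applied to special thermoelastic models by Durek; we know that work only at second hand (see \cite{JR}). To the best of our knowledge, global existence for \eqref{e1}--\eqref{e5} with nonlinear $\sigma$ and large data has remained open. We prove it under DiPerna's structural hypothesis on $\sigma$ and a mild growth condition.

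The obstacle is the $L^\infty$ bound on $(u,v)$. The invariant regions of the isothermal system tolerate a force in $L^1(0,T;L^\infty(\Omega))$. But the heat released by shocks is controlled only as a finite measure, and for such sources the heat equation does not place $\theta_x$ in that space. Moreover, the wave speed grows with the amplitude that one is trying to bound.

Our argument is related to an idea of Colli and Kurima \cite{CK}. In the non-viscous limit of a phase separation system they have no control of the time derivatives of the two summands of the entropy $c_s\ln\theta+\lambda(\varphi)$. They treat the sum as a single unknown, estimate it directly, and afterwards subtract the summand that the energy controls. The first of our two steps loosely adapts this idea, and the second resembles it.

First, a truncated combination of $\ln\theta$ and $u$ serves as a multiplier. It gives exponential decay of the energy norm before any $L^\infty$ bound is known.

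Second, we write the dangerous part of $\theta_x$ as the time derivative of a bounded function $\Theta$. We never estimate $\Theta_t$. Instead we take $v+\Theta$ as the unknown in the Riemann invariants. The function $\Theta$ is a primitive of a corrected temperature, localized at a length equal to the inverse of the largest wave speed. With this choice only the logarithm of that speed is lost, and the estimate closes.

Other ingredients also have precedents. The maximum principle is modelled on \cite{CCS}. Riemann invariants modified by integral terms were used for the isentropic Euler equations by Tsuge \cite{Ts}. The primitive of the velocity is a classical tool for viscous gases \cite{KS}, and our multiplier is a nonlinear relative of those of linear thermoelasticity \cite{MR}. The comparison with classical solutions is Dafermos' relative entropy method \cite{Da79}, used in \cite{CMT} for linear $\sigma$.

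\section{Statement of the problem and main results}

We denote by (P) the problem \eqref{e1}--\eqref{e5} and work under the following conditions.
\begin{enumerate}
\item[(C1)] $\kappa$ and $\mu$ are positive constants.
\item[(C2)] $I\subset\R$ is an open interval, $\sigma=W'\in C^\infty(I)$ and $\sigma'>0$. There is $u_*\in I$ such that $(r-u_*)\sigma''(r)>0$ for $r\ne u_*$.
\item[(C3)] The function $Z(r):=\int_{u_*}^r\sqrt{\sigma'}$ maps $I$ onto $\R$, and for some constant $N>0$
\[
\sigma'(r)\le N(1+|Z(r)|)^N\quad\mbox{for all }r\in I .
\]
\item[(C4)] $u_0,v_0\in L^\infty(\Omega)$, and $u_0$ takes its values in a compact interval $K_0\subset I$. Moreover $\theta_0\in L^1(\Omega)$ and $\theta_0\ge\underline\theta$ a.e.\ for some constant $\underline\theta>0$.
\end{enumerate}
The laws \eqref{ex1} and \eqref{ex2} satisfy (C2) and (C3). The case $\mu<0$ reduces to (C1) by changing the signs of $u$ and $v$.

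We write $Q_T:=\Omega\times(0,T)$, $\|\cdot\|_p$ for the norm of $L^p(\Omega)$, and $\overline\phi:=\io\phi$. The H\"older seminorm in $x$ is denoted by $[\,\cdot\,]_\alpha$. We also put
\[
S:=\sigma(u)-\mu\theta,\quad \eta_*:=W(u)+\tfrac12v^2,\quad \cE:=\theta+\eta_*,\quad
\ell:=\ln\theta,\quad s:=\ell+\mu u .
\]
A subscript $0$ refers to the initial data. An {\it entropy pair} is a pair $(\eta,q)$ of $C^2$ functions of $(u,v)$ with $q_u=-\sigma'(u)\eta_v$ and $q_v=-\eta_u$. An example is $(\eta_*,-v\sigma(u))$.

A constant {\it depends on the data} if it depends only on $\kappa$, $\mu$, $\sigma$, $K_0$, $\underline\theta$ and upper bounds for $\|v_0\|_\infty$ and $\|\theta_0\|_1$.

\begin{df}
A triplet $(u,v,\theta)$ is an {\it entropy solution} of (P) if the following holds. For every $T>0$, the function $u|_{Q_T}$ is measurable with values in a compact subset of $I$, $\theta>0$ a.e., and
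\[
v\in L^\infty(Q_T),\quad \theta\in L^\infty(0,T;L^1(\Omega)),\quad \ell\in L^2(0,T;H^1(\Omega)).
\]
For all $\varphi\in C_c^\infty(\Omega\times[0,\infty))$, with $\varphi\ge0$ in \eqref{w4},
\begin{align}
&\iint(u\varphi_t-v\varphi_x)+\io u_0\varphi(0)=0, \label{w1}\\
&\iint(v\varphi_t-S\varphi_x)+\io v_0\varphi(0)=0, \label{w2}\\
&\iint(\cE\varphi_t-Sv\varphi_x+\kappa\theta\varphi_{xx})+\io\cE_0\varphi(0)=0, \label{w3}\\
&\iint(s\varphi_t-\kappa\ell_x\varphi_x+\kappa\ell_x^2\varphi)+\io s_0\varphi(0)\le0. \label{w4}
\end{align}
\end{df}

\begin{df}
A {\it classical solution} of (P) on $[0,T]$ is a triplet of $C^1$ functions on $\Omega\times[0,T]$, with $u\in I$, $\theta>0$ and $\theta_{xx}$ continuous, which satisfies \eqref{e1}--\eqref{e3} and \eqref{e5} pointwise.
\end{df}

We can now state our results.

\begin{thm}\label{T1}
Assume {\rm(C1)--(C4)}. Then {\rm(P)} has an entropy solution with the following properties.
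\begin{enumerate}
\item[\rm(i)] There are a compact interval $K\subset I$ and a constant $C>0$, both depending on the data, such that
\[
u\in K,\quad |v|\le C,\quad \theta\ge1/C\quad\mbox{a.e.\ in }\Omega\times(0,\infty).
\]
\item[\rm(ii)] For every $T>0$, the norms $\|\theta\|_{L^{5/2}(Q_T)}$ and $\|\theta_x\|_{L^{10/9}(Q_T)}$ are bounded in terms of $T$ and the data.
\item[\rm(iii)] For every entropy pair with $\eta$ convex,
\[
\eta(u,v)_t+q(u,v)_x\le-\mu\,\eta_v(u,v)\theta_x\quad\mbox{in }\mathcal D'(\Omega\times(0,\infty)).
\]
\end{enumerate}
\end{thm}

\begin{thm}\label{T2}
Assume {\rm(C1)--(C4)} and put
\[
\theta_\infty:=\io\Bigl(\theta_0+W(u_0)-W(\overline{u_0})+\tfrac12(v_0-\overline{v_0})^2\Bigr).
\]
There are $C,\omega>0$ depending on the data such that the solution constructed for Theorem~{\rm\ref{T1}} satisfies
\[
\|u(t)-\overline{u_0}\|_2^2+\|v(t)-\overline{v_0}\|_2^2+\|\theta(t)-\theta_\infty\|_1^2\le Ce^{-\omega t}
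\quad\mbox{for a.a.\ }t>0 .
\]
\end{thm}

The last theorem shows that these solutions continue the classical ones, and that such a continuation is needed for every material in our class.

\begin{thm}\label{T3}
Assume {\rm(C1)--(C4)} and let $T>0$.
\begin{enumerate}
\item[\rm(i)] If {\rm(P)} has a classical solution on $[0,T]$, then every entropy solution coincides with it a.e.\ in $Q_T$.
\item[\rm(ii)] Let $(u_0,v_0)$ be smooth and not constant. For all large $n\in\mathbb N$ there is no classical solution on $[0,T]$ with the data $(u_0(nx),v_0(nx),1)$.
\end{enumerate}
\end{thm}

\begin{remark}\label{clamped}
If $u_0,\theta_0$ are even and $v_0$ is odd, our construction preserves these symmetries. Hence it solves the problem on $(0,\frac12)$ with the boundary conditions $v=\theta_x=0$, understood through the reflected weak formulation.
\end{remark}

\begin{remark}
The proof needs the isothermal wave speed to be independent of $\theta$, so the ideal gas is not covered. We do not claim uniqueness after the classical solution has broken down. The approximation uses artificial viscosity, and we do not treat the limit of vanishing Newtonian viscosity.
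\end{remark}

Section~\ref{S3} introduces the approximation. Section~\ref{S4} contains the estimates that follow from the entropy balance, and Section~\ref{S5} the $L^\infty$ bound. Theorems~\ref{T1} and~\ref{T2} are proved in Section~\ref{S6}, and Theorem~\ref{T3} in Section~\ref{S7}.

\section{Approximations}\label{S3}

The problem is unchanged if a constant is added to $v$ or an affine function to $W$. Writing $\bar u:=\overline{u_0}$, we may therefore assume
\[
\overline{v_0}=0,\qquad W(\bar u)=\sigma(\bar u)=0 .
\]
By (C2) we have $\sigma'\ge\sigma_*:=\sigma'(u_*)>0$. Hence
\begin{equation}\label{Wb}
\tfrac{\sigma_*}{2}(r-\bar u)^2\le W(r)\le(r-\bar u)\sigma(r)\quad\mbox{for all }r\in I .
\end{equation}

For $\ep\in(0,1]$ we put $\kappa_\ep:=\kappa+\ep$ and consider
\begin{equation*}\tag*{(P)$_\ep$}
\begin{cases}
u_t=v_x+\ep u_{xx},\\
v_t=\sigma(u)_x-\mu\theta_x+\ep v_{xx},\\
\theta_t=\kappa_\ep\theta_{xx}-\mu\theta v_x+D,\qquad D:=\ep\bigl(v_x^2+\sigma'(u)u_x^2\bigr),\\
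(u,v,\theta)(0)=(u_{0\ep},v_{0\ep},\theta_{0\ep}).
\end{cases}
\end{equation*}
The initial values are the convolutions of $u_0,v_0,\theta_0$ with an even nonnegative mollifier of width $\ep$. They have the same means and obey the same bounds as the original data. By Jensen's inequality, the energy
\[
E=E_\ep:=\io\bigl(\theta_{0\ep}+\eta_*(u_{0\ep},v_{0\ep})\bigr)
\]
satisfies $\underline\theta\le E\le\theta_\infty$. Also $E_\ep\to\theta_\infty$ as $\ep\searrow0$.

\begin{lem}\label{global}
For every $\ep\in(0,1]$, problem {\rm(P)$_\ep$} has a smooth solution on $\Omega\times[0,\infty)$ with $u\in I$ and $\theta>0$.
\end{lem}

This is proved at the end of Section~\ref{S5}. We first record some tools and a local result.

\begin{remark}
Let $G(t)$ be the heat semigroup on $\Omega$. For $1\le p\le\infty$ and $n=1,2$,
\begin{equation}\label{G}
\|\partial_x^nG(t)\phi\|_\infty\le Ct^{-\frac n2-\frac1{2p}}e^{-t}\|\phi\|_p .
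\end{equation}
The same holds for $n=0$ if $\overline\phi=0$. Moreover,
\begin{equation}\label{G1}
\|G(t)\phi\|_{H^1(\Omega)}\le C(1+t^{-3/4})\|\phi\|_1 .
\end{equation}
\end{remark}

\begin{lem}\label{local}
Problem {\rm(P)$_\ep$} has a unique smooth solution on a maximal interval $[0,T_\ep)$, and $\theta>0$ there. If $u$ stays in a compact subset of $I$ and $(u,v,\theta)$ is bounded in $H^1(\Omega)^3$ on bounded subsets of $[0,T_\ep)$, then $T_\ep=\infty$.
\end{lem}

\begin{proof}
The system is semilinear with a constant diagonal diffusion matrix. Its lower-order terms map $H^1(\Omega)^3$ into $L^1(\Omega)^3$. They are Lipschitz continuous on bounded sets on which $u$ ranges in a compact subset of $I$. By \eqref{G1}, the contraction principle gives a local solution in $C([0,T];H^1(\Omega)^3)$, with $T$ uniform on such sets. This yields the continuation criterion. Smoothness follows from the usual $L^p$ and Schauder bootstrap. Since $D\ge0$, the maximum principle gives $\theta>0$.
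\end{proof}

\begin{remark}
Put $U:=(u,v)$. For every entropy pair, the solution of (P)$_\ep$ satisfies
\begin{equation}\label{pair}
\eta(U)_t+q(U)_x=\ep\,\eta(U)_{xx}-\ep\nabla^2\eta(U)(U_x,U_x)-\mu\,\eta_v(U)\theta_x .
\end{equation}
For $\eta=\eta_*$ the second term on the right is $-D$. Adding the equation for $\theta$ gives
\begin{equation}\label{en}
\cE_t-(Sv)_x=\kappa\theta_{xx}+\ep\cE_{xx}.
\end{equation}
With the entropy production $\pi:=\kappa_\ep\ell_x^2+D/\theta\ge0$, we also have
\begin{equation}\label{ent}
\ell_t=\kappa_\ep\ell_{xx}-\mu v_x+\pi,\qquad s_t=\kappa\ell_{xx}+\ep s_{xx}+\pi .
\end{equation}
The means $\overline u=\bar u$, $\overline v=0$ and $\overline\cE=E$ are conserved. In particular there is a periodic function $Y$ with $Y_x=v$ and $\overline Y=0$. It satisfies
\begin{equation}\label{Y}
Y_t-\ep Y_{xx}=S-\overline S,\qquad \|Y\|_\infty\le\|v\|_2 .
\end{equation}
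\end{remark}

\section{Estimates for (P)$_\ep$ from the entropy balance}\label{S4}

In this section and the next, $(u,v,\theta)$ is the solution from Lemma~\ref{local} and $t\in[0,T_\ep)$. The letters $C,C_1,C_2,\dots$ denote positive constants depending on the data, but not on $\ep$ or $t$. We introduce the following functions of time:
\begin{gather*}
P:=\io\pi,\qquad R:=P^{1/2}+P,\qquad X:=\io(u-\bar u)\sigma(u),\\
\cH:=\io\Bigl(\eta_*+\theta-E-E\ln\frac\theta E\Bigr)=E(\ln E-\overline\ell).
\end{gather*}
By \eqref{ent},
\begin{equation}\label{Hp}
\overline\ell\,'=P,\qquad \cH'=-EP,\qquad
\|\ell-\overline\ell\|_\infty\le\|\ell_x\|_2\le(P/\kappa)^{1/2}.
\end{equation}

\begin{lem}\label{basic}
There are constants $C,C_1>0$ such that
\begin{align}
&\|u-\bar u\|_2+\|v\|_2+\|\theta\|_1\le C,\qquad \theta\ge1/C, \label{b1}\\
&\|\theta\|_\infty\le C(1+P),\qquad
\|\theta-\overline\theta\|_\infty+\|\theta_x\|_1+\ep\|u_x\|_2\le CR, \label{b2}\\
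&\|\sigma(u)\|_1\le C_1(X^{1/2}+X), \label{b3}\\
&\io\eta_*+\|\sqrt\theta-\sqrt E\|_2^2\le\cH\le C(\|v\|_2^2+X+P). \label{b4}
\end{align}
\end{lem}

\begin{proof}
The first bound in \eqref{b1} follows from $\overline\cE=E$ and \eqref{Wb}. Since $\pi\ge0$, Duhamel's formula for \eqref{ent} and \eqref{G} give
\[
\ell(t)\ge\ln\underline\theta
-C\sup_\tau\|v(\tau)\|_2\int_0^\infty(\kappa_\ep\tau)^{-3/4}e^{-\kappa_\ep\tau}\,d\tau\ge-C .
\]

Next, $\|\theta-\overline\theta\|_\infty\le\|\theta_x\|_1$ and
\[
\|\theta_x\|_1\le\|\theta\|_2\|\ell_x\|_2\le(E\|\theta\|_\infty P/\kappa)^{1/2}.
\]
As $\overline\theta\le E$, this yields $\|\theta\|_\infty\le C(1+P)$ and then $\|\theta_x\|_1\le CR$. Also
\[
\sigma_*\ep^2\|u_x\|_2^2\le\io D\le\|\theta\|_\infty P\le CR^2 .
\]
This proves \eqref{b2}.

Fix $r_0>0$ such that $K_0+[-r_0,r_0]\subset I$. Where $|u-\bar u|\le r_0$ we have $\sigma(u)^2\le C(u-\bar u)\sigma(u)$. Elsewhere $|\sigma(u)|\le(u-\bar u)\sigma(u)/r_0$. Hence \eqref{b3} holds.

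The first inequality in \eqref{b4} follows from $r-1-\ln r\ge(\sqrt r-1)^2$. For the second, write
\[
\cH=E\ln(E/\overline\theta)+E\ln\io e^{\ell-\overline\ell}.
\]
Since $E-\overline\theta=\io\eta_*$ and $\overline\theta\ge1/C$, the first term is at most $C(\|v\|_2^2+X)$ by \eqref{Wb}. Let $d:=\|\ell-\overline\ell\|_\infty$. If $d\le1$, the inequality $e^r\le1+r+r^2$ for $|r|\le1$ gives $\ln\io e^{\ell-\overline\ell}\le d^2$. If $d>1$, the same bound is trivial. We conclude by \eqref{Hp}.
\end{proof}

\begin{lem}\label{decay}
There are constants $C,\omega>0$ such that
\begin{equation}\label{d1}
\cH(t)+\int_t^{T_\ep}(P+X)\le Ce^{-\omega t}.
\end{equation}
Consequently,
\begin{equation}\label{d2}
\int_0^{T_\ep}\bigl(R+\cH+\|\sigma(u)\|_1\bigr)\le C .
\end{equation}
\end{lem}

\begin{proof}
Put $\delta:=\mu/(32C_1)$. Choose a smooth function $\beta$ with $\beta(r)=r$ for $|r|\le\delta$, with $\beta''$ bounded, and with
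\[
0\le\beta'\le1,\qquad |\beta(r)|\le\min\{|r|,2\delta\}.
\]
We define
\[
b:=\beta(\ell-\overline\ell),\qquad \phi:=b+\frac\mu2(u-\bar u),\qquad J:=-\io\phi Y .
\]
Below, $\beta'$ and $\beta''$ are evaluated at $\ell-\overline\ell$. From \eqref{ent}, \eqref{Hp} and the equation for $u$ we obtain
\[
\phi_t=\Bigl(F-\frac\mu2v\Bigr)_x+g_0,
\]
where
\begin{align*}
F&:=\kappa_\ep\beta'\ell_x+\mu(1-\beta')v+\frac{\ep\mu}2u_x,\\
g_0&:=\beta'(\pi-P)-\kappa_\ep\beta''\ell_x^2+\mu\beta''\ell_xv .
\end{align*}
Together with \eqref{Y}, this gives
\begin{align}\label{Jp}
J'+\frac\mu2(\|v\|_2^2+X)
&=\io(F+\ep\phi_x)v-\io g_0Y\\
&\quad-\io(b-\overline b)\sigma(u)+\mu\io(\phi-\overline\phi)(\theta-\overline\theta).\notag
\end{align}

By \eqref{Hp}, at times when $P\le\kappa\delta^2$ we have $\beta'\equiv1$ and $\beta''\equiv0$. At all other times $1\le CP$. Hence \eqref{b1} and \eqref{b2} imply
\[
\|F+\ep\phi_x\|_2\le CR,\qquad \|g_0\|_1\le CP,\qquad
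\|b-\overline b\|_\infty\le\min\{4\delta,CP^{1/2}\}.
\]
Since $\|v\|_2\le C$, the first two terms on the right of \eqref{Jp} are bounded by $CP^{1/2}\|v\|_2+CP$. By \eqref{b3} and the choice of $\delta$,
\[
\Bigl|\io(b-\overline b)\sigma(u)\Bigr|\le CP^{1/2}X^{1/2}+\frac\mu8X .
\]
We also have $\|u-\bar u\|_2\le C\min\{1,X^{1/2}\}$. Thus \eqref{b2} gives
\[
\Bigl|\io(\phi-\overline\phi)(\theta-\overline\theta)\Bigr|
\le CR\bigl(\|b-\overline b\|_\infty+\|u-\bar u\|_2\bigr)\le CP+CP^{1/2}X^{1/2}.
\]
Young's inequality now turns \eqref{Jp} into
\[
J'+\frac\mu4(\|v\|_2^2+X)\le C_2P .
\]

Because $\theta$ and $E$ are bounded from below, $|\ell-\ln E|\le C|\sqrt\theta-\sqrt E|$. Therefore $\|b\|_1\le2\|\ell-\ln E\|_1\le C\cH^{1/2}$. By \eqref{Wb}, \eqref{Y} and \eqref{b4}, it follows that $|J|\le C_3\cH$.

Choose $C_4$ with $C_4\ge C_3+1$ and $C_4\underline\theta\ge C_2+\mu/4$, and put $L:=C_4\cH+J$. Then $\cH\le L\le C\cH$, and by \eqref{Hp} and \eqref{b4},
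\[
L'\le-\frac\mu4(\|v\|_2^2+X+P)\le-\omega L
\]
for some $\omega>0$. Since $\cH(0)\le E\ln(E/\underline\theta)\le C$, we get $L\le Ce^{-\omega t}$. Integrating the first inequality from $t$ to $T_\ep$ completes the proof of \eqref{d1}.

Finally, apply the Schwarz inequality to $P^{1/2}$ and $X^{1/2}$ on each interval $(n,n+1)\cap(0,T_\ep)$ and sum over $n$. With \eqref{b3}, this yields \eqref{d2}.
\end{proof}

\section{Uniform bounds for the strain and the velocity}\label{S5}

In this section we bound
\[
M(t):=\max_{\Omega}\bigl(|v(t)|+|Z(u(t))|\bigr)
\]
and prove Lemma~\ref{global}. The estimates are expressed through
\begin{equation}\label{Gam}
\Gamma(t):=1+\int_0^tM\,(R+\cH).
\end{equation}

We begin by separating from $\theta_x$ a part which acts as a friction. Put
\begin{equation}\label{vt}
k:=\frac{\mu E}\kappa>0,\qquad \vartheta:=\theta-\overline\theta-kY,
\qquad\mbox{so that}\quad\theta_x=kv+\vartheta_x .
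\end{equation}
Then $\overline\vartheta=0$ and $\|\vartheta\|_1\le C$. The equation for $\theta$ reads
\[
\theta_t-\ep\theta_{xx}=(\kappa\theta_x-\mu\theta v)_x+\mu\theta_xv+D .
\]
In view of \eqref{Y}, it follows that
\begin{equation}\label{vteq}
\vartheta_t-\ep\vartheta_{xx}=(\kappa\vartheta_x+f)_x+g,
\end{equation}
where
\[
f:=-\mu(\theta-E)v,\qquad
g:=\mu\theta_xv+D-\io(\mu\theta_xv+D)-k(S-\overline S).
\]

\begin{lem}\label{holder}
There is a constant $C>0$ such that, for all $\alpha\in[\frac12,1)$,
\[
\int_0^t\bigl(\|D\|_1+\|f\|_\infty+\|g\|_1\bigr)+(1-\alpha)\int_0^t[\vartheta]_\alpha\le C\,\Gamma(t).
\]
\end{lem}

\begin{proof}
We integrate \eqref{pair} with $\eta=\eta_*$ and use \eqref{b2}:
\[
\int_0^t\|D\|_1\le E+\mu\int_0^tM\|\theta_x\|_1\le C\Gamma(t).
\]
Since $0\le E-\overline\theta=\io\eta_*\le\cH$, estimate \eqref{b2} also gives
\[
\|f\|_\infty\le CM(R+\cH),\qquad
\|g\|_1\le C\bigl(MR+\|D\|_1+\|\sigma(u)\|_1+R\bigr).
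\]
By \eqref{d2}, the first integral in the statement is at most $C\Gamma(t)$.

For any periodic function $\psi$ we have $[\psi]_\alpha\le2\|\psi\|_\infty^{1-\alpha}\|\psi_x\|_\infty^\alpha$. Thus \eqref{G} implies, whenever $\overline{\psi_2}=0$,
\[
[G(\tau)(\partial_x\psi_1+\psi_2)]_\alpha
\le C\tau^{-\frac{1+\alpha}2}e^{-\tau}\bigl(\|\psi_1\|_\infty+\|\psi_2\|_1\bigr),
\]
with $C$ independent of $\alpha$. Moreover $\int_0^\infty\tau^{-(1+\alpha)/2}e^{-\tau}d\tau\le3/(1-\alpha)$. Equation \eqref{vteq} is a heat equation with diffusivity $\kappa_\ep\ge\kappa$, and $\overline g=0$. Duhamel's formula and Fubini's theorem therefore give
\[
\int_0^t[\vartheta]_\alpha\le\frac C{1-\alpha}
\Bigl(\|\vartheta(0)\|_1+\int_0^t(\|f\|_\infty+\|g\|_1)\Bigr),
\]
which completes the proof.
\end{proof}

The bound on $[\vartheta]_\alpha$ degenerates as $\alpha\nearrow1$, so it gives no control of $\|\vartheta_x\|_\infty$. The next lemma removes $\vartheta_x$ from the momentum equation.

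\begin{lem}\label{key}
Let $t_1\in(0,T_\ep)$, and let $\Lambda\ge e^2$ satisfy $\sqrt{\sigma'(u)}\le\Lambda$ on $\Omega\times[0,t_1]$. Then
\[
\max_{[0,t_1]}M\le C\,\Gamma(t_1)\ln\Lambda ,
\]
where $C$ is independent of $t_1$ and $\Lambda$.
\end{lem}

\begin{proof}
We choose
\[
h:=\frac1\Lambda,\qquad\alpha:=1-\frac1{\ln\Lambda}\in[\tfrac12,1),
\qquad\mbox{so that}\quad h^{\alpha-1}=\Lambda h^\alpha=e .
\]
For periodic functions $\psi$ we define
\[
A\psi(x):=\frac1h\int_0^h\psi(x+y)\,dy,\qquad
B\psi(x):=-\int_0^h\Bigl(1-\frac yh\Bigr)\psi(x+y)\,dy .
\]
Both operators commute with derivatives. An integration by parts gives
\begin{equation}\label{AB}
B\psi_x=\psi-A\psi .
\end{equation}
Directly from the definitions,
\begin{equation}\label{ABb}
\|B\psi\|_\infty\le\|\psi\|_1,\quad
\|A\psi_x\|_\infty\le h^{\alpha-1}[\psi]_\alpha,\quad
\|\psi-A\psi\|_\infty\le h^\alpha[\psi]_\alpha .
\end{equation}
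Now set
\[
\Theta:=\frac\mu\kappa B\vartheta,\qquad V:=v+\Theta .
\]
Since $\overline\vartheta=0$ and $\|\vartheta\|_1\le C$,
\begin{equation}\label{Th}
\|\Theta\|_\infty\le C\min\{1,[\vartheta]_\alpha\}.
\end{equation}
Applying $\frac\mu\kappa B$ to \eqref{vteq} and using \eqref{AB}, we find
\[
\Theta_t-\ep\Theta_{xx}=\mu\vartheta_x-\mu A\vartheta_x+\frac\mu\kappa(f-Af+Bg).
\]
By \eqref{vt}, the momentum equation is
\[
v_t-\ep v_{xx}=\sigma(u)_x-\mu kv-\mu\vartheta_x .
\]
The terms $\pm\mu\vartheta_x$ cancel in the sum, and we arrive at
\begin{equation}\label{uV}
u_t-\ep u_{xx}=V_x+r_1,\qquad V_t-\ep V_{xx}=\sigma(u)_x-\mu kV+r_2,
\end{equation}
where
\[
r_1:=-\frac\mu\kappa(\vartheta-A\vartheta),\qquad
r_2:=\mu k\Theta-\mu A\vartheta_x+\frac\mu\kappa(f-Af+Bg).
\]
Put $\rho(t):=\Lambda\|r_1(t)\|_\infty+\|r_2(t)\|_\infty$, which is continuous in $t$. By \eqref{ABb}, \eqref{Th} and the choice of $h$ and $\alpha$,
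\[
\rho\le C\bigl([\vartheta]_\alpha+\|f\|_\infty+\|g\|_1\bigr).
\]
Hence Lemma~\ref{holder} yields
\begin{equation}\label{rho}
\int_0^{t_1}\rho\le C\,\Gamma(t_1)\ln\Lambda .
\end{equation}

For $i,j\in\{-1,1\}$ let $z:=iV+jZ(u)$. Since $(Z')^2=\sigma'$, system \eqref{uV} implies
\begin{equation}\label{z}
z_t-ijZ'(u)z_x-\ep z_{xx}=-\mu k\,iV-\ep\,jZ''(u)u_x^2+jZ'(u)r_1+ir_2 .
\end{equation}
Let $\nu>0$, and suppose that the function
\[
|V|+|Z(u)|-\int_0^t\rho-\nu t
\]
attains its maximum over $\Omega\times[0,t_1]$ at a point with $t>0$. Choose $i,j$ such that $iV\ge0$ and $jZ(u)\ge0$ at that point. Then $z-\int_0^t\rho-\nu t$ attains its maximum there too. At this point we thus have
\[
z_t\ge\rho+\nu,\qquad z_x=0,\qquad z_{xx}\le0 .
\]
By (C2), $Z''$ and $Z$ have the same sign, so $jZ''(u)\ge0$. The right-hand side of \eqref{z} is therefore at most $\rho$, while the left-hand side is at least $\rho+\nu$. This contradiction shows that the maximum is attained at $t=0$.

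Letting $\nu\searrow0$ and returning from $V$ to $v$, we obtain
\[
\max_{[0,t_1]}M\le M(0)+2\max_{[0,t_1]}\|\Theta\|_\infty+\int_0^{t_1}\rho .
\]
The assertion follows from (C4), \eqref{Th} and \eqref{rho}.
\end{proof}

\begin{lem}\label{unif}
There are a compact interval $K\subset I$ and a constant $C>0$, both depending on the data, such that $u\in K$ and $|v|\le C$ on $\Omega\times[0,T_\ep)$, and
\begin{equation}\label{u1}
\int_0^{T_\ep}\|D\|_1\le C,\qquad \int_0^t\io\theta^{5/2}\le C(1+t).
\end{equation}
\end{lem}

\begin{proof}
Let $m(t):=e+\max_{[0,t]}M$. By (C3), Lemma~\ref{key} applies with $t_1=t$ and $\ln\Lambda\le C\ln m(t)$. Hence
\[
m\le C\,\Gamma\ln m .
\]
Since $\ln m\le2m^{1/2}$, we first get $m\le C\Gamma^2$. Inserting this in the logarithm gives $m\le C\Gamma(1+\ln\Gamma)$. By \eqref{Gam},
\[
\frac d{dt}\ln(1+\ln\Gamma)=\frac{M(R+\cH)}{\Gamma(1+\ln\Gamma)}\le C(R+\cH).
\]
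In view of \eqref{d2}, $\Gamma$ is bounded on $[0,T_\ep)$, and so is $M$. As $Z$ is a homeomorphism of $I$ onto $\R$, the bounds on $u$ and $v$ follow. Lemma~\ref{holder} now gives
\[
\int_0^{T_\ep}\bigl(\|D\|_1+[\vartheta]_{1/2}\bigr)\le C .
\]

Averaging over intervals of length $h\in(0,1]$ shows that
\[
\|\vartheta\|_\infty\le h^{-1}\|\vartheta\|_1+h^{1/2}[\vartheta]_{1/2}.
\]
We take $h=(1+[\vartheta]_{1/2})^{-2/3}$ and recall \eqref{vt}. This yields
\[
\io\theta^{5/2}\le E\|\theta\|_\infty^{3/2}\le C(1+[\vartheta]_{1/2}),
\]
and \eqref{u1} follows.
\end{proof}

\begin{proof}[Proof of Lemma~{\rm\ref{global}}]
In this proof the constants may depend on $\ep$. Suppose that $T_\ep<\infty$, and put $y:=\|u_x\|_2^2+\|v_x\|_2^2$. We test the three equations of (P)$_\ep$ by $-u_{xx}$, $-v_{xx}$ and $\theta$, respectively. Using Lemma~\ref{unif} and $-\io\theta^2v_x=2\io\theta\theta_xv$, we obtain
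\begin{align*}
&y'\le C_\ep\bigl(y+\|\theta_x\|_2^2\bigr),\\
&\frac d{dt}\|\theta\|_2^2+\kappa\|\theta_x\|_2^2\le C\|\theta\|_2^2+C\|\theta\|_\infty\,y .
\end{align*}
By \eqref{b2} and \eqref{d1}, $\|\theta\|_\infty\in L^1(0,T_\ep)$. Gronwall's lemma therefore bounds $y+(C_\ep/\kappa)\|\theta\|_2^2$ on $[0,T_\ep)$. Then $D-\mu\theta v_x$ is bounded in $L^1(\Omega)$, and \eqref{G1} shows that $\theta$ is bounded in $H^1(\Omega)$. This contradicts Lemma~\ref{local}.
\end{proof}

\section{Passage to the limit as $\ep\searrow0$}\label{S6}

We use the following known result. It is DiPerna's theorem for the elasticity system with one inflection point \cite{DP}, combined with Murat's lemma \cite{Mu}; see also the chapter on compensated compactness in \cite{Da}.

\begin{lem}\label{DiP}
Assume {\rm(C2)} and let $K\subset I$ be a compact interval. Let $U_n=(u_n,v_n)$ be bounded in $L^\infty(Q_T)^2$, with $u_n\in K$. Suppose that, for every entropy pair on $K\times\R$, the sequence $\eta(U_n)_t+q(U_n)_x$ is the sum of a sequence tending to zero in $H^{-1}(Q_T)$ and a sequence bounded in $L^1(Q_T)$. Then a subsequence of $U_n$ converges a.e.\ in $Q_T$.
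\end{lem}

Indeed, these distributions are bounded in $W^{-1,\infty}$. Murat's lemma makes them precompact in $H^{-1}_{\rm loc}$, which is DiPerna's hypothesis. His theorem is usually stated for $I=\R$. This is no restriction, since $\sigma$ can be extended from a compact neighbourhood of $K\cup\{u_*\}$ to $\R$ with (C2) preserved.

\begin{proof}[Proof of Theorem~{\rm\ref{T1}}]
Let $(u_\ep,v_\ep,\theta_\ep)$ be the solution of (P)$_\ep$, and let $T>0$. By Lemma~\ref{unif}, $U_\ep$ ranges in a fixed compact subset of $I\times\R$, and
\[
\ep\|\partial_xU_\ep\|_{L^2(Q_T)}^2\le C .
\]
By \eqref{Hp}, \eqref{b1} and \eqref{d1}, $\ell_\ep$ is bounded in $L^2(0,T;H^1(\Omega))$. Thus \eqref{u1} and H\"older's inequality show that $\partial_x\theta_\ep=\theta_\ep\partial_x\ell_\ep$ is bounded in $L^{10/9}(Q_T)$.

Consequently, the first term on the right of \eqref{pair} is $O(\ep^{1/2})$ in $H^{-1}(Q_T)$, and the other two are bounded in $L^1(Q_T)$. Hence Lemma~\ref{DiP} applies to $U_\ep$.

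By \eqref{ent} and \eqref{d1}, $\partial_t\ell_\ep$ is bounded in $L^1(0,T;H^{-1}(\Omega))$. So $\ell_\ep$ is precompact in $L^2(Q_T)$ by the Aubin--Lions--Simon lemma \cite[Corollary~4]{Si}.

A diagonal argument gives a sequence $\ep=\ep_j\searrow0$ and functions $u,v,\ell$ such that, with $\theta:=e^\ell$ and for every $T>0$,
\begin{align*}
&(u_\ep,v_\ep,\theta_\ep)\to(u,v,\theta)&&\mbox{a.e.\ in }Q_T,\\
&(u_\ep,v_\ep)\to(u,v)&&\mbox{strongly in }L^p(Q_T)^2\mbox{ for all }p<\infty,\\
&\theta_\ep\to\theta,\quad\ell_\ep\to\ell&&\mbox{strongly in }L^2(Q_T),\\
&\partial_x\ell_\ep\to\ell_x&&\mbox{weakly in }L^2(Q_T),\\
&\partial_x\theta_\ep\to\theta_x&&\mbox{weakly in }L^{10/9}(Q_T).
\end{align*}
The strong convergence of $\theta_\ep$ uses the bound \eqref{u1}. The limit inherits the regularity required of an entropy solution, as well as (i) and (ii).

The initial values of $u_\ep$, $v_\ep$, $\cE_\ep$ and $s_\ep$ converge in $L^1(\Omega)$. For $s_\ep$ this holds because $\ln$ is Lipschitz continuous on $[\underline\theta,\infty)$. We multiply the first two equations of (P)$_\ep$ and \eqref{en} by $\varphi$, and move all derivatives onto $\varphi$. Passing to the limit gives \eqref{w1}--\eqref{w3}.

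For $\varphi\ge0$, the second identity in \eqref{ent} gives
\[
\iint\bigl(s_\ep(\varphi_t+\ep\varphi_{xx})-\kappa\,\partial_x\ell_\ep\,\varphi_x
+\kappa|\partial_x\ell_\ep|^2\varphi\bigr)+\io s_\ep(0)\varphi(0)\le0 .
\]
Weak lower semicontinuity yields \eqref{w4}.

Finally, let $\eta$ be convex. We drop the nonpositive Hessian term in \eqref{pair}. Since $\eta_v(U_\ep)$ converges strongly in $L^{10}(Q_T)$, we can pass to the limit in the product $\eta_v(U_\ep)\partial_x\theta_\ep$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{T2}}]
The Schwarz inequality and \eqref{b1} give
\[
\|\theta_\ep-E_\ep\|_1\le C\|\sqrt{\theta_\ep}-\sqrt{E_\ep}\|_2 .
\]
Hence, by \eqref{Wb}, \eqref{b4} and \eqref{d1},
\[
\|u_\ep(t)-\bar u\|_2^2+\|v_\ep(t)\|_2^2+\|\theta_\ep(t)-E_\ep\|_1^2\le Ce^{-\omega t}.
\]
Since $E_\ep\to\theta_\infty$, Fatou's lemma gives the assertion for a.a.\ $t>0$.
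\end{proof}

\section{Comparison with classical solutions}\label{S7}

\begin{proof}[Proof of Theorem~{\rm\ref{T3}}]
(i) Let $(u,v,\theta)$ be an entropy solution and $(\tilde u,\tilde v,\tilde\theta)$ a classical solution with the same data. We write $\tilde\sigma:=\sigma(\tilde u)$, $\tilde\ell:=\ln\tilde\theta$ and $d:=\ell-\tilde\ell$. The relative energy is
\[
\mathcal R:=\io\Bigl(\tfrac12(v-\tilde v)^2
+\bigl[W(u)-W(\tilde u)-\tilde\sigma(u-\tilde u)\bigr]
+\bigl[\theta-\tilde\theta-\tilde\theta d\bigr]\Bigr).
\]
Each of its three summands is nonnegative. Expanding,
\[
\mathcal R=\io\bigl(\cE-\tilde vv-\tilde\sigma u-\tilde\theta\ell\bigr)
+\io\bigl(\tfrac12\tilde v^2-W(\tilde u)+\tilde\sigma\tilde u-\tilde\theta+\tilde\theta\tilde\ell\bigr).
\]
By \eqref{w3}, $\io\cE=\io\cE_0$ for a.a.\ $t$. By density, $C^1$ test functions are allowed in \eqref{w1}, \eqref{w2} and \eqref{w4}. In the form integrated over $(0,t)$, for a.a.\ $t\in(0,T)$, we thus have
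\begin{align*}
\frac d{dt}\io\tilde vv&=\io(\tilde v_tv-\tilde v_xS),\\
\frac d{dt}\io\tilde\sigma u&=\io(\tilde\sigma_tu-\tilde\sigma_xv),\\
\frac d{dt}\io\tilde\theta\ell&\ge\io\bigl(\tilde\theta_t\ell+\mu\tilde\theta_xv
-\kappa\tilde\theta_x\ell_x+\kappa\tilde\theta\ell_x^2\bigr).
\end{align*}
The last line combines \eqref{w4} and \eqref{w1}. The derivative of the second integral in the expansion of $\mathcal R$ is
\[
\io\bigl(-\tilde v_x(\tilde\sigma-\mu\tilde\theta)+\tilde\sigma_t\tilde u+\tilde\theta_t\tilde\ell\bigr).
\]
When we combine these relations, the terms containing $v$ cancel by \eqref{e2}. We then insert $\tilde\sigma_t=\sigma'(\tilde u)\tilde v_x$ and \eqref{heat}, and integrate $\tilde\theta_{xx}d$ by parts. The result is
\begin{align*}
\mathcal R(t)+\kappa\int_0^t\!\io\tilde\theta\,d_x^2
&\le\int_0^t\!\io\tilde v_x\bigl[\sigma(u)-\tilde\sigma-\sigma'(\tilde u)(u-\tilde u)\bigr]\\
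&\quad-\mu\int_0^t\!\io\tilde v_x\bigl[\theta-\tilde\theta-\tilde\theta d\bigr].
\end{align*}
On $Q_T$ the functions $u$ and $\tilde u$ range in a compact subinterval of $I$, and $\tilde v_x$ is bounded. So the right-hand side is at most a constant times $\int_0^t\mathcal R$. Gronwall's lemma gives $\mathcal R=0$ a.e., and the two solutions coincide.

(ii) We keep the normalization of Section~\ref{S3}. Suppose that for infinitely many $n$ there is a classical solution $(u_n,v_n,\theta_n)$ on $[0,T]$ with the stated data. By (i), it coincides with the solution from Theorem~\ref{T1}, and also with the translate of that solution by $1/n$. Hence it is $1/n$-periodic in $x$. Moreover, the bounds (i) and (ii) of Theorem~\ref{T1} hold uniformly in $n$.

Classical solutions satisfy \eqref{pair} with $\ep=0$. By Lemma~\ref{DiP}, a subsequence of $(u_n,v_n)$ therefore converges a.e. Periodicity and the conservation of the means identify the limit as $(\bar u,0)$. Integrating \eqref{pair} with $\eta=\eta_*$ gives
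\[
\int_0^T\!\io\eta_*(u_n,v_n)
=T\io\eta_*(u_0,v_0)-\mu\int_0^T(T-t)\io v_n\,\partial_x\theta_n .
\]
The left-hand side tends to zero. So does the last term, because $v_n\to0$ in $L^{10}(Q_T)$ and $\partial_x\theta_n$ is bounded in $L^{10/9}(Q_T)$. Thus $\io\eta_*(u_0,v_0)=0$. By \eqref{Wb}, $(u_0,v_0)$ is constant, which is a contradiction.
\end{proof}

\end{document}
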